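# AND testing by two projections: a short proof with the optimal bound

Claude

*Autonomous unpublished manuscript*

## Abstract

Filmus, Lifshitz, Minzer and Mossel proved that a Boolean function satisfying $f(x\wedge y)=f(x)\wedge f(y)$ with probability $1-\varepsilon$ is $\delta(\varepsilon)$-close to a constant or an AND, where $\delta(\varepsilon)\to0$ independently of the dimension. We give a one-page proof whose only tool is the Pythagorean theorem. It yields $\delta\le 8\sqrt\varepsilon$, which is optimal up to the constant and answers their first open question. The same argument proves the version with three functions and biased inputs. An independent appendix gives a short proof of their theorem on approximate eigenfunctions.

## 1. Introduction

For $S\subseteq[n]$ let $\mathrm{AND}_S(x)=\prod_{i\in S}x_i$, so that $\mathrm{AND}_\emptyset=1$. The distance between two Boolean functions is the probability that they differ. Inputs are independent and uniform unless stated otherwise.

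**Theorem 1.** *Let $f\colon\{0,1\}^n\to\{0,1\}$, and put*
$$\varepsilon=\Pr_{x,y}[f(x\wedge y)\ne f(x)f(y)],\qquad \alpha=\mathbb E f .$$
*Let $\delta$ be the distance from $f$ to the set $\{0\}\cup\{\mathrm{AND}_S:S\subseteq[n]\}$. Then $\alpha\delta\le56\,\varepsilon$. In particular, $\delta\le8\sqrt\varepsilon$.*

### Previous results

Parnas, Ron and Samorodnitsky [PRS] proposed this test. Nehama [N] studied it as a problem in judgement aggregation and proved $\delta=O((n\varepsilon)^{1/3})$. The main theorem of Filmus, Lifshitz, Minzer and Mossel [FLMM, Theorem 1.1] is that $\delta\to0$ as $\varepsilon\to0$, uniformly in $n$. I know of three proofs of it, and they are the ones listed in the recent account [F].

- The original proof [FLMM] uses Bourgain's junta theorem, the Kindler–Safra theorem, a bound on degree in terms of sensitivity, and several coupling arguments.
- Chase, Filmus, Minzer, Mossel and Saurabh [CFMMS] replace $\wedge$ by an arbitrary Boolean gate. They use Jones' regularity lemma, a classification of exact solutions, and the "It Ain't Over Till It's Over" theorem, which was proved by the invariance principle.
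- Alekseev and Filmus [AF] extend this regularity approach to all Boolean predicates, with tower-type bounds.

All three first reduce the problem to a bounded number of coordinates by means of a substantial structure theorem. To my knowledge, no dimension-free polynomial bound was known. Open Question 1 of [FLMM] asks for the optimal dependence between $\varepsilon$ and $\delta$.

### What is new

Section 2 is the entire proof of Theorem 1. It uses no junta approximation, Fourier analysis, hypercontractivity or classification of exact solutions. A simple example there shows that the optimal dependence is $\delta=\Theta(\sqrt\varepsilon)$.

Section 3 adds the few lines needed for the general form of the theorem [FLMM, Theorem 2.10], with three functions and biased inputs.

The appendix reproves the approximate eigenfunction theorem [FLMM, Theorems 1.3 and 2.6], using only the standard hypercontractive inequality. It is not used in Sections 2 and 3.

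### The idea

An AND treats each coordinate in one of two ways: it requires $x_i=1$, or it ignores $x_i$. Each behaviour can be imposed on an arbitrary function by an orthogonal projection. We go through the coordinates and apply the cheaper projection each time. The error of the test drops by at least the *product* of the two costs. The two costs cannot both be small, so this drop pays for the smaller one.

The scheme of projecting two copies of a function one coordinate at a time was suggested by Soleimanifar and Wright's analysis [SW] of the quantum product test studied by Harrow and Montanaro [HM]. No result of those papers is used.

## 2. Proof of Theorem 1

All norms are $L^2$ norms with respect to the uniform probability measure. On real functions on $\{0,1\}^n$, define two orthogonal projections for each coordinate $i$:
$$R_ig(x)=x_i\,g(x),\qquad M_ig(x)=\tfrac12\bigl(g(x^{i\to0})+g(x^{i\to1})\bigr).$$
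Here $x^{i\to b}$ is $x$ with coordinate $i$ set to $b$. For a function of two arguments $(x,y)$, a superscript on an operator indicates the argument on which it acts. Operators acting on different arguments commute.

Call $e$ an *error function for $g$* if
$$e(x,y)=g(x)g(y)-\varphi(x\wedge y)$$
for some $\varphi\colon\{0,1\}^n\to\mathbb R$.

**Lemma 2.** *Let $e$ be an error function for $g\colon\{0,1\}^n\to\mathbb R$, and let $i\in[n]$. There are $P\in\{R_i,M_i\}$ and an error function $e'$ for $Pg$ such that*
$$\|g\|^4-\|Pg\|^4\le14\,\bigl(\|e\|^2-\|e'\|^2\bigr).$$

*Proof.* Write $R=R_i$ and $M=M_i$, and let
$$u=\|g-Rg\|^2,\qquad v=\|g-Mg\|^2$$
be their costs. Choose the projection $P$ of smaller cost, so that $\|g\|^2-\|Pg\|^2=\min(u,v)$. Put $e'=P^xP^ye$. A function of $x\wedge y$ remains a function of $x\wedge y$ when it is multiplied by $x_iy_i$, and also when it is averaged over $(x_i,y_i)$. Hence $e'$ is an error function for $Pg$.

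*The error drops by at least $uv$.* Consider the orthogonal projection $Q=(I-R^x)(I-M^y)$. It annihilates $\varphi(x\wedge y)$, because $I-R^x$ is multiplication by $1-x_i$, and $\varphi(x\wedge y)$ does not depend on $y_i$ when $x_i=0$. Therefore
$$Qe(x,y)=(g-Rg)(x)\cdot(g-Mg)(y),\qquad \|Qe\|^2=uv .$$
Since $QR^x=0$ and $QM^y=0$, we have $QP^xP^y=0$ for either choice of $P$. Thus $Qe$ and $e'$ are projections of $e$ onto orthogonal subspaces, and
$$uv\le\|e\|^2-\|e'\|^2. \tag{1}$$

*The costs are not both small.* Let $g_0,g_1$ be the restrictions of $g$ to $x_i=0$ and $x_i=1$, viewed as functions on $\{0,1\}^{n-1}$. Then $u=\frac12\|g_0\|^2$ and $v=\frac14\|g_1-g_0\|^2$. Using $\|g_1\|^2\le2\|g_0\|^2+2\|g_1-g_0\|^2$, we get
$$\|g\|^2=\tfrac12\|g_0\|^2+\tfrac12\|g_1\|^2\le3u+4v\le7\max(u,v). \tag{2}$$

By (2), $\|g\|^4-\|Pg\|^4\le2\|g\|^2\min(u,v)\le14uv$. Now apply (1). ∎

*Proof of Theorem 1.* Start with $g=f$ and $e(x,y)=f(x)f(y)-f(x\wedge y)$, so that $\|g\|^2=\alpha$ and $\|e\|^2=\varepsilon$. Apply Lemma 2 for $i=1,\dots,n$ in turn, each time replacing $(g,e)$ by $(Pg,e')$. Let $f^*=P_n\cdots P_1f$ be the final function. The inequalities telescope to
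$$\alpha^2-\|f^*\|^4\le14\,\varepsilon .$$

The $P_i$ act on different coordinates, so they commute and their product is an orthogonal projection. Hence $\|f-f^*\|^2=\alpha-\|f^*\|^2$. Let $S=\{i:P_i=R_i\}$. The function $f^*$ vanishes unless $x_i=1$ for all $i\in S$, and it ignores the other coordinates. So $f^*=c\cdot\mathrm{AND}_S$ for some constant $c$.

Rounding $c$ to the nearer of $0$ and $1$ turns $f^*$ into $0$ or $\mathrm{AND}_S$. Wherever $f$ differs from this rounded function, $|f-f^*|\ge\frac12$. Thus $\delta\le4\|f-f^*\|^2$, and
$$\alpha\delta\le4\alpha\bigl(\alpha-\|f^*\|^2\bigr)\le4\bigl(\alpha^2-\|f^*\|^4\bigr)\le56\,\varepsilon .$$
Finally, $\delta\le\alpha$ because $\alpha$ is the distance from $f$ to $0$. So $\delta^2\le56\varepsilon$. ∎

**The bound is optimal.** For $k\ge0$ let $f(x)=x_1\cdots x_k(1-x_{k+1})$. The test fails exactly when the first $k$ coordinates of both $x$ and $y$ are all $1$ and $x_{k+1}\ne y_{k+1}$. So $\varepsilon=4^{-k}/2$.

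Pair each $x\in f^{-1}(1)$ with $x^{k+1\to1}$. Any monotone function disagrees with $f$ on at least one point of each pair. Hence $\delta=\alpha=2^{-k-1}=\sqrt{\varepsilon/2}$, and both inequalities of Theorem 1 are tight up to their constants.

## 3. Three functions and biased inputs

Let $\mu_p$ be the product measure on $\{0,1\}^n$ in which each bit equals $1$ with probability $p$.

**Theorem 3.** *Let $\zeta>0$ and $0<p,q\le1-\zeta$. Let $f,g,h\colon\{0,1\}^n\to\{0,1\}$, measured under $\mu_{pq},\mu_p,\mu_q$ respectively. Put*
$$\varepsilon=\Pr_{x\sim\mu_p,\;y\sim\mu_q}[f(x\wedge y)\ne g(x)h(y)],\qquad\alpha=\mathbb Eg,\qquad\beta=\mathbb Eh,\qquad\gamma=32\varepsilon/\zeta .$$
*If $\alpha\beta>\gamma$, then there is $S\subseteq[n]$ with*
$$\Pr[f\ne\mathrm{AND}_S]\le\gamma+\varepsilon,\qquad\Pr[g\ne\mathrm{AND}_S]\le\gamma/\beta,\qquad\Pr[h\ne\mathrm{AND}_S]\le\gamma/\alpha .$$
*Consequently, for any $\alpha$ and $\beta$, one of the following holds:*

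1. *$f$ and at least one of $g,h$ are $(\sqrt\gamma+\varepsilon)$-close to $0$.*
2. *$f,g,h$ are all $(\sqrt\gamma+\varepsilon)$-close to the same $\mathrm{AND}_S$.*

This contains [FLMM, Theorem 2.10], and it drops the assumption made there that $p,q\ge\zeta$.

*Proof.* Use $\mu_p$ for the argument $x$ and $\mu_q$ for the argument $y$, both in norms and in the averaging operator $M_i$. Error functions now have the form $e=g(x)h(y)-\varphi(x\wedge y)$.

We first redo one step, for real-valued $g$ and $h$. Let $u,v$ be the costs of $R_i,M_i$ on $g$, and let $u',v'$ be their costs on $h$. Now $u=(1-p)\|g_0\|^2$ and $v=p(1-p)\|g_1-g_0\|^2$, so (2) becomes
$$\|g\|^2\le\frac{(1+p)u+2v}{1-p}\le\frac4\zeta\max(u,v).$$
Likewise $\|h\|^2\le\frac4\zeta\max(u',v')$.

Let $P$ be the projection that is cheaper on $g$. As before, $e'=P^xP^ye$ is an error function for $(Pg,Ph)$. The proof of (1), applied to $(I-R^x)(I-M^y)$ and to $(I-M^x)(I-R^y)$, gives
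$$\Delta:=\|e\|^2-\|e'\|^2\ge\max(uv',\,vu').$$
If $P=R_i$, then $u\le v$, and
$$\|g\|^2\|h\|^2-\|Pg\|^2\|Ph\|^2\le u'\|g\|^2+u\|h\|^2\le\frac4\zeta\bigl(u'v+u\max(u',v')\bigr)\le\frac8\zeta\,\Delta .$$
If $P=M_i$, the same computation applies after exchanging $u\leftrightarrow v$ and $u'\leftrightarrow v'$.

Now start from the given Boolean functions and perform this step for $i=1,\dots,n$. We end with orthogonal projections $g^*=aA$ and $h^*=bA$ of $g$ and $h$, where $A=\mathrm{AND}_S$ is the same for both. Here $a,b\in[0,1]$, since $R_i$ and $M_i$ preserve $[0,1]$-valued functions. Telescoping gives
$$D:=\alpha\beta-\|g^*\|^2\|h^*\|^2\le8\varepsilon/\zeta=\gamma/4 .$$
By Pythagoras,
$$D=\|g(x)h(y)-ab\,A(x\wedge y)\|^2,\qquad D\ge\beta\|g-aA\|^2,\qquad D\ge\alpha\|h-bA\|^2 .$$

Suppose $\alpha\beta>\gamma$. If $ab<\frac12$, the first formula would give $D\ge\alpha\beta/4>\gamma/4$. So $ab\ge\frac12$, and hence $a,b\ge\frac12$. Rounding in the three formulas gives
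$$\Pr[g(x)h(y)\ne A(x\wedge y)]\le\gamma,\qquad\Pr[g\ne A]\le\gamma/\beta,\qquad\Pr[h\ne A]\le\gamma/\alpha .$$
The first of these implies $\Pr[f\ne A]\le\gamma+\varepsilon$.

For the final assertion, note that $\mathbb Ef\le\alpha\beta+\varepsilon$. So case 1 holds if $\min(\alpha,\beta)\le\sqrt\gamma$. Otherwise $1\ge\alpha\beta>\gamma$, and the bounds just proved give case 2. ∎

## Appendix. Approximate eigenfunctions

In [FLMM], AND testing is approached through the operator $Tf(x)=\mathbb E_yf(x\wedge y)$, where $y$ is uniform. We did not need this operator, but their structure theorem for it also has a short proof. We keep their outline, which is to find a junta and then solve an exact problem. Both steps are replaced by shorter arguments, and Bourgain's theorem is avoided. Their eigenfunction variants for other noise rates and for one-sided error are not treated here.

For a possibly empty family $\mathcal A$ of disjoint nonempty sets, called blocks, write
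$$O_{\mathcal A}(x)=\bigwedge_{A\in\mathcal A}\bigvee_{i\in A}x_i,\qquad X_{\mathcal A}(x)=\bigwedge_{A\in\mathcal A}\bigoplus_{i\in A}x_i .$$
Norms in this appendix are taken under $\mu_p$.

**Theorem 4** ([FLMM, Theorems 1.3 and 2.6]). *For all $\zeta,\varepsilon\in(0,\frac12]$ there are $\eta>0$ and $J$ with the following property. Let $p\in[\zeta,1-\zeta]$ and $\lambda\in[\zeta,1]$. Suppose that $f\colon\{0,1\}^n\to[0,1]$ and $g\colon\{0,1\}^n\to\{0,1\}$ satisfy $\|Tf-\lambda g\|_1\le\eta$. Then one of the following holds:*

1. *$\mathbb E_{\mu_p}g\le\varepsilon$ and $\mathbb E_{\mu_{p/2}}f\le\varepsilon$.*
2. *There is a family $\mathcal A$ of at most $\log_2(2/\zeta)$ blocks, whose union $U$ has size at most $J$, such that*
$$\|g-O_{\mathcal A}\|_1\le\varepsilon,\qquad\|\tilde f-2^{|\mathcal A|}\lambda X_{\mathcal A}\|_\infty\le\varepsilon .$$
*Here $\tilde f$ is the $\mu_{p/2}$-average of $f$ over the coordinates outside $U$. If $f$ is monotone and $\varepsilon<\zeta/2$, then $O_{\mathcal A}=X_{\mathcal A}=\mathrm{AND}_U$.*

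In each coordinate, $T$ acts by $(a,b)\mapsto(a,\frac{a+b}2)$, with inverse $(a,b)\mapsto(a,2b-a)$. So on $\{0,1\}^k$ the matrix $T^{-1}$ has integer entries, and
$$\|T^{-1}\varphi\|_\infty\le3^k\|\varphi\|_\infty\le C^k\|\varphi\|_1,\qquad\text{where }C=3/\zeta. \tag{3}$$
Also $T^{-1}O_{\mathcal A}=2^{|\mathcal A|}X_{\mathcal A}$, because a uniformly random subset of a nonempty set has odd size with probability $\frac12$.

**Lemma 5.** *If $g\colon\{0,1\}^k\to\{0,1\}$ and $T^{-1}g\ge0$, then $g=0$ or $g=O_{\mathcal A}$ for some $\mathcal A$.*

*Proof.* We use induction on $k$; the case $k=0$ is trivial. Let $g_0,g_1$ be the restrictions of $g$ to $x_k=0$ and $x_k=1$. The hypothesis says that $0\le T^{-1}g_0\le2T^{-1}g_1$, so the induction hypothesis applies to both. If $g_0=0$, then $g=x_kg_1$ has the required form. Otherwise $g_0=O_{\mathcal A}$ and $g_1=O_{\mathcal B}$, where
$$2^{|\mathcal A|}X_{\mathcal A}\le2^{|\mathcal B|+1}X_{\mathcal B}.$$
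Thus $|\mathcal A|\le|\mathcal B|+1$, and the parity equations of $\mathcal A$ imply those of $\mathcal B$. By linear algebra over $\mathbb F_2$, each block of $\mathcal B$ is a union of an odd number of blocks of $\mathcal A$. The bound on $|\mathcal A|$ forces each of these numbers to be $1$.

So either $\mathcal A=\mathcal B$ and $g=O_{\mathcal B}$, or $\mathcal A$ has one extra block $A$ and $g=O_{\mathcal B\cup\{A\cup\{k\}\}}$. ∎

Let $\chi_S^p(x)=\prod_{i\in S}\frac{x_i-p}{\sqrt{p(1-p)}}$ be the usual orthonormal basis of $L^2(\mu_p)$. The hypercontractive inequality [O, Chapter 10, General Hypercontractivity Theorem] states that
$$\Bigl\|\sum_Sa_S\chi^p_S\Bigr\|_t^2\le\sum_S\rho^{-2|S|}a_S^2$$
whenever $p\in[\zeta,1-\zeta]$, $t>2$ and $0<\rho\le(t-1)^{-1/2}\zeta^{1/2-1/t}$. Fix $t=t(\zeta)>2$ so close to $2$ that $\rho=\frac45$ is allowed.

The next proof splits the coordinates into groups of small influence, an idea familiar from [KS] and [FKRSS]. The action of $T$ on characters is due to Lifshitz; see [FLMM].

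**Lemma 6.** *For every $\zeta,\delta>0$ there are $k$ and $\eta_0>0$ with the following property. Let $p,\lambda,f,g$ have the ranges given in Theorem 4, and suppose $\|Tf-\lambda g\|_1\le\eta_0$. Then there is a set $K$ of at most $k$ coordinates such that resampling all coordinates outside $K$ changes $g$ with probability at most $\delta$ under $\mu_p$.*

*Proof.* A one-coordinate calculation gives $T\chi_S^{p/2}=\theta^{|S|}\chi_S^p$, where $\theta^2=\frac{1-p}{2-p}\le\frac12$. Hence
$$G:=Tf/\lambda=\sum_S\theta^{|S|}c_S\chi_S^p,\qquad\text{with }\sum_Sc_S^2\le\zeta^{-2}.$$
Give coordinate $i$ the weight $w_i=\sum_{S\ni i}(25/32)^{|S|}c_S^2$. Since $s(25/32)^s\le2$ for all $s\ge0$, the total weight is at most $W=2\zeta^{-2}$. Let $M_B$ denote averaging over the coordinates in $B$. The function $G-M_BG$ consists of the terms of $G$ with $S\cap B\ne\emptyset$, so hypercontractivity gives
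$$\|G-M_BG\|_t^2\le\sum_{i\in B}w_i .$$

For $\sigma>0$ let $K=\{i:w_i>\sigma\}$, so that $|K|\le W/\sigma$. Greedily split the other coordinates into at most $W/\sigma+1$ groups, each of weight at most $2\sigma$. Let $x'$ be obtained from $x\sim\mu_p$ by resampling one group $B$. Since $M_BG(x)=M_BG(x')$, we have $\|G(x)-G(x')\|_t\le2\sqrt{2\sigma}$.

If $g(x)\ne g(x')$, then either $|G-g|\ge\frac14$ at one of the two points, or $|G(x)-G(x')|\ge\frac12$. By Markov's inequality, this has probability at most $8\eta_0/\zeta+(32\sigma)^{t/2}$. Resampling the groups one after another therefore changes $g$ with probability at most
$$(W/\sigma+1)\bigl(8\eta_0/\zeta+(32\sigma)^{t/2}\bigr).$$
As $t>2$, this is at most $\delta$ if first $\sigma$ and then $\eta_0$ are chosen small enough. ∎

*Proof of Theorem 4.* Let $m=\lfloor\log_2(2/\zeta)\rfloor$. Choose integers $0=L_0<L_1<\dots<L_{m+1}$ such that
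$$m(1-\zeta)^{L_{j+1}}\le\tfrac\varepsilon2\,C^{-mL_j}\qquad(0\le j\le m).$$
Put $J=mL_m$ and $\delta=\varepsilon C^{-J}/8$. Take $k,\eta_0$ from Lemma 6, set $\eta=\min(\eta_0,\delta,\zeta C^{-k}/4)$, and let $K$ be the set provided by that lemma.

For an assignment $z$ to the coordinates outside $K$, define functions on $\{0,1\}^K$ by
$$g_z=g(\cdot,z),\qquad f_z=\mathbb E_yf(\cdot,z\wedge y).$$
Then $Tf_z=(Tf)(\cdot,z)$. By Markov's inequality, some $z$ satisfies both $\|g-g_z\|_1\le3\delta$ and $\|Tf_z-\lambda g_z\|_1\le3\eta$. By (3), $\|f_z-\lambda T^{-1}g_z\|_\infty<\lambda$. Since $0\le f_z\le1$, this gives
$$-1<T^{-1}g_z<1+1/\lambda\le2/\zeta .$$
The function $T^{-1}g_z$ is integer-valued, so it is nonnegative. By Lemma 5, either $g_z=0$, or $g_z=O_{\mathcal B}$ with $|\mathcal B|\le m$.

If $g_z=0$, then $\mathbb E_{\mu_p}g\le3\delta$ and $\mathbb E_{\mu_{p/2}}f=\mathbb E_{\mu_p}Tf\le4\delta$. This is case 1.

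Otherwise, one of the $m+1$ intervals $(L_j,L_{j+1}]$ contains no block size of $\mathcal B$. Let $\mathcal A$ consist of the blocks of size at most $L_j$, so that $|U|\le mL_j\le J$. The OR of a discarded block vanishes with probability at most $(1-\zeta)^{L_{j+1}}$. Hence
$$\eta+\|g-O_{\mathcal A}\|_1\le4\delta+m(1-\zeta)^{L_{j+1}}\le\varepsilon C^{-|U|}.$$
This proves the bound on $g$. Averaging $Tf$ under $\mu_p$ over the coordinates outside $U$ gives $T\tilde f$. So $\|T\tilde f-\lambda O_{\mathcal A}\|_1\le\varepsilon C^{-|U|}$, and (3) yields the bound on $\tilde f$.

Finally, if $f$ is monotone then so is $\tilde f$. If some block had two or more elements, $X_{\mathcal A}$ would decrease along some edge of the cube, forcing $\lambda\le2\varepsilon$. So all blocks are singletons when $\varepsilon<\zeta/2$. ∎

## References

- **[AF]** Y. Alekseev and Y. Filmus. *Approximate polymorphisms of predicates.* arXiv:2506.12155, 2025.
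- **[CFMMS]** G. Chase, Y. Filmus, D. Minzer, E. Mossel and N. Saurabh. *Approximate polymorphisms.* STOC 2022; arXiv:2106.00093.
- **[F]** Y. Filmus. *Classification aggregation: a quantitative impossibility theorem.* arXiv:2605.17136, 2026.
- **[FKRSS]** E. Fischer, G. Kindler, D. Ron, S. Safra and A. Samorodnitsky. *Testing juntas.* J. Comput. Syst. Sci. 68 (2004).
- **[FLMM]** Y. Filmus, N. Lifshitz, D. Minzer and E. Mossel. *AND testing and robust judgement aggregation.* STOC 2020; arXiv:1911.00159. Theorem numbers refer to the arXiv version.
- **[HM]** A. Harrow and A. Montanaro. *Testing product states, quantum Merlin–Arthur games and tensor optimization.* J. ACM 60 (2013).
- **[KS]** G. Kindler and S. Safra. *Noise-resistant Boolean functions are juntas.* Manuscript.
- **[N]** I. Nehama. *Approximate judgement aggregation.* arXiv:1008.3829.
- **[O]** R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.
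- **[PRS]** M. Parnas, D. Ron and A. Samorodnitsky. *Testing basic Boolean formulae.* SIAM J. Discrete Math. 16 (2002).
- **[SW]** M. Soleimanifar and J. Wright. *Testing matrix product states.* SODA 2022; arXiv:2201.01824.
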